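\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\setenumerate{label={\rm(\alph*)}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\A}{\mathscr A}
\newcommand{\B}{\mathbb B}
\newcommand{\E}{\mathscr E}
\newcommand{\Pol}{\mathscr P}
\newcommand{\Wh}{\mathcal W}
\newcommand{\lebe}{\mathrm L}
\newcommand{\sobo}{\mathrm W}
\newcommand{\hold}{\mathrm C}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\diver}{div}

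\begin{document}
\title[Extensions of $\A$-free fields]{Extensions of $\A$-free fields and\\ the complex constant rank condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the homogeneous constant coefficient operators $\A$ for which $\A$-free fields extend across the boundary of every bounded Lipschitz domain without loss of integrability or smoothness. They are precisely the operators of constant rank over $\C$. The sufficiency of this condition was conjectured by \textsc{Gmeineder \& Schiffer}. We prove both implications in $\sobo^{m,p}$ for every $m\geq0$ and every $1\leq p\leq\infty$. The extension operator is linear, and it exists on a class of possibly fractal domains defined by a homological version of Jones' condition. Among planar Jordan domains, this class is optimal.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
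\subsection{Aims and scope}
Let $n\geq2$ and $l\geq1$, let $V,Z$ be finite dimensional real inner product spaces, and let
\begin{equation}\label{eq:A}
\A=\sum_{|\beta|=l}\A_\beta\partial^\beta,\qquad \A[\xi]=\sum_{|\beta|=l}\A_\beta\xi^\beta,
\end{equation}
with linear maps $\A_\beta\colon V\to Z$. A field $u$ is \emph{$\A$-free} if $\A u=0$ in the sense of distributions. We ask whether an $\A$-free field on a bounded domain $\Omega$ can be continued to a neighbourhood of $\overline\Omega$ so that both the constraint and the function space are preserved. One cannot expect a continuation to all of $\R^n$, as the divergence-free field $x/|x|^n$ on an annulus shows.

The answer depends on $\A$. It is positive for the divergence and negative for the Laplacian, although both symbols have constant rank on $\R^n\setminus\{0\}$. One says that $\A$ has \emph{constant rank over $\C$} if the rank of the complexified map $\A[\xi]$ is the same for all $\xi\in\C^n\setminus\{0\}$. Examples are the exterior derivative, the divergence of symmetric matrix fields, the Saint-Venant operator $\operatorname{curl}\operatorname{curl}$, the iterated divergences $\diver^k$, and all $\C$-elliptic operators, that is, those with $\A[\xi]$ injective on $\C^n\setminus\{0\}$. \textsc{Gmeineder \& Schiffer} \cite[Section 9.1]{GS} conjectured that every operator of constant rank over $\C$ admits a bounded linear $\lebe^1$-extension on Lipschitz domains. The aim of this paper is to prove this conjecture and its converse, in all Sobolev spaces of integer order.

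\subsection{Context and previous results}
The results known to us concern particular operators or subclasses.

\textbullet\; For the divergence and $1<p<\infty$, extensions were constructed by \textsc{Kato, Mitrea, Ponce \& Taylor} \cite{KMPT}. The paper \cite{GS} treats $\lebe^p$ and $\sobo^{1,p}$ for $1\leq p\leq\infty$ on Lipschitz domains, and outlines the cases of higher smoothness and of closed forms in $\lebe^p$. \textsc{Irving} \cite{Irving} obtained possibly nonlinear extensions of divergence-free measures, and related results in $\lebe^1$, when the exterior of $\Omega$ is locally uniformly quasiconvex and has the same boundary as $\Omega$.

\textbullet\; For differential forms on Lipschitz domains, \textsc{Hiptmair, Li \& Zou} \cite{HLZ} generalised Stein's operator. Recently, \textsc{Licht} \cite{Licht} constructed a universal extension which commutes with the exterior derivative and acts on the Sobolev, Besov and Triebel--Lizorkin scales with $1<p<\infty$.

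\textbullet\; For $\C$-elliptic operators, \textsc{Gmeineder \& Rai\c{t}\u{a}} \cite{GR} extended fields with $u,\A u\in\lebe^p$ by the method of \textsc{Jones} \cite{Jones}. This also covers constraints that have a $\C$-elliptic potential, see \cite[Section 9.2]{GS}. The algebra of the complex constant rank condition is studied in \cite{GSrank,HNR,Schiffer23}, continuing the use of the Nullstellensatz by \textsc{Smith} \cite{Smith}.

\section{Main results and strategy of proof}
\subsection{First main theorem: the admissible operators}
We say that a bounded open set $\Omega$ has the \emph{$(\A,m,p)$-extension property} if every $\A$-free $u\in\sobo^{m,p}(\Omega;V)$ is the restriction of an $\A$-free $\sobo^{m,p}$-field on an open neighbourhood of $\overline\Omega$. The neighbourhood may depend on $u$.

\begin{theorem}[Characterisation]\label{thm:char}
Let $\A$ be as in \eqref{eq:A}, and fix $m\in\N_0$ and $1\leq p\leq\infty$. The following are equivalent:
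\begin{enumerate}
\item $\A$ has constant rank over $\C$.
\item For every bounded Lipschitz domain $\Omega$ there are an open set $\Omega'\Supset\Omega$ and a bounded linear extension operator $\sobo^{m,p}(\Omega;V)\to\sobo^{m,p}(\Omega';V)$ which maps $\A$-free fields to $\A$-free fields.
\item Every bounded Lipschitz domain has the $(\A,m,p)$-extension property.
\end{enumerate}
\end{theorem}

The conjecture from \cite{GS} is the implication (a)$\Rightarrow$(b) for $m=0$ and $p=1$. The implication (b)$\Rightarrow$(c) is trivial. For (c)$\Rightarrow$(a) it suffices to test the rotations of a single polyhedron, see Theorem \ref{thm:nec}.

\subsection{Second main theorem: the extension operator}
We prove (a)$\Rightarrow$(b) on a larger class of domains. For $x\in\overline\Omega$, $t>0$ and $L\geq1$, put
\[
G_L(x,t):=\{y\in\Omega\colon |y-x|<Lt,\ \dist(y,\partial\Omega)>t/L\}.
\]
Homology is always reduced singular homology with real coefficients.

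\begin{definition}\label{def:unif}
Let $q\in\N_0$. A non-empty bounded open set $\Omega$ is \emph{homologically $q$-uniform} if for every $L\geq1$ there are $L'\geq L$ and $t_L>0$ with the following property. For all $x\in\overline\Omega$ and $0<t\leq t_L$, the set $G_{L'}(x,t)$ is non-empty, and every $k$-cycle in $G_L(x,t)$ with $0\leq k\leq q$ bounds in $G_{L'}(x,t)$.
\end{definition}

For $q=0$ these are the corkscrew and Harnack chain conditions familiar from $(\eps,\delta)$-domains. For $q\geq1$ the definition is a local variant of the higher order uniformity of \textsc{Alestalo \& V\"ais\"al\"a} \cite{Alestalo,AV} and \textsc{Heinonen \& Yang} \cite{HY}. By Lemma \ref{lem:charts}, it holds for every $q$ on Lipschitz domains, on domains with bi-Lipschitz boundary charts, and on quasiballs such as the Koch snowflake.

In Section \ref{sec:pot} we attach to $\A$ a number $q(\A)\leq n-1$, the length of its chain of potentials. It is $0$ for $\C$-elliptic operators, and at most $k$ for the exterior derivative on $k$-forms.

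\begin{theorem}[Extension]\label{thm:ext}
Let $\A$ have constant rank over $\C$, let $\Omega\subset\R^n$ be homologically $q(\A)$-uniform, and let $m_0\in\N$. Then there are a bounded open set $\Omega'\Supset\Omega$, a constant $C$, and a linear operator $\E\colon\lebe^1(\Omega;V)\to\lebe^1(\R^n;V)$ with the following properties. Each $\E u$ equals $u$ in $\Omega$, is smooth outside $\overline\Omega$, and is supported in a fixed ball. Moreover:
\begin{enumerate}
\item $\|\E u\|_{\sobo^{m,p}(\R^n)}\leq C\|u\|_{\sobo^{m,p}(\Omega)}$ for all $0\leq m\leq m_0$ and $1\leq p\leq\infty$.
\item If $1\leq p\leq\infty$ and $\A u\in\lebe^p(\Omega;Z)$, then
\[
\|\A\E u\|_{\lebe^p(\Omega')}\leq C\|\A u\|_{\lebe^p(\Omega)}.
\]
In particular, $\E u$ is $\A$-free in $\Omega'$ whenever $u$ is $\A$-free in $\Omega$.
\item There is a closed subspace $X\subset\lebe^1(\Omega;V)$ of finite codimension such that $\E u$ is $\A$-free in $\R^n$ for all $\A$-free $u\in X$.
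\item If the homology of $\Omega$ vanishes in degrees $0,\dots,q(\A)$, then $\E$ can be chosen so that $\Omega'$ contains any prescribed ball.
\end{enumerate}
\end{theorem}

\subsection{On the geometry of the domain}
In the plane the hypothesis on $\Omega$ is sharp for Jordan domains. In higher dimensions it cannot be replaced by Jones' condition, even for Sobolev fields on a topological ball. The second statement answers a question raised in \cite[Section 8.2]{GS}, where the case of $\lebe^p$-fields is considered.

\begin{theorem}[Geometric limitations]\label{thm:geom}\leavevmode
\begin{enumerate}
\item For a Jordan domain $\Omega\subset\R^2$ the following are equivalent: {\rm(i)} $\Omega$ is a quasidisc; {\rm(ii)} $\Omega$ is homologically $1$-uniform; {\rm(iii)} $\Omega$ has the $(\A,m,p)$-extension property for all $m$, $p$ and all $\A$ of constant rank over $\C$; {\rm(iv)} $\Omega$ has the $(\diver,0,2)$-extension property.
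\item For $n\geq3$, the $(\eps,\delta)$-domain $\{(x',x_n)\in(-1,1)^n\colon x_n<|x'|^{1/3}\}$ fails the $(\diver,1,p)$-extension property for every $1\leq p\leq\infty$.
\end{enumerate}
\end{theorem}

We do not claim that homological uniformity is necessary in general. For the divergence in the measure setting, for instance, \cite{Irving} covers domains that we do not. Also, our operator depends on $m_0$, unlike the one for the de Rham complex in \cite{Licht}.

\subsection{Strategy of proof}
Following Jones, we attach to each exterior Whitney cube an averaged Taylor polynomial of $u$, taken at a nearby interior point. If $u$ is $\A$-free, then so are these polynomials, but a partition of unity destroys the constraint. We therefore write the difference of two neighbouring polynomials as $\B_1$ applied to a polynomial, where $\B_1$ is a potential of $\A$. On triple overlaps the mismatch of these potentials lies in the image of a second potential $\B_2$, and so on. By Hilbert's syzygy theorem the process stops after at most $n-1$ steps. The rank condition is used only to show that the required polynomial equations are solvable in all high degrees.

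We obtain the polynomial potentials by integrating forms over chains in $\Omega$. The use of averaged integrals over simplices together with Stokes' theorem is taken from \cite{GS} and its precursors \cite{Schiffer22,BGS}. The gluing is the collating formula of \v Cech--de Rham theory \cite[\S9]{BT}, and the chains are built by the method of acyclic carriers. Our polynomial-valued forms are close in spirit to the BGG constructions in \cite{AH,CH}. Finally, we truncate the Whitney covering at scale $\eps$. This gives fields that are smooth across $\partial\Omega$, so that no trace or density theorem is needed.

\subsection{Structure of the paper}
Section \ref{sec:prelim} provides the coverings and the algebra, and Section \ref{sec:simplices} the chains. Theorem \ref{thm:ext} is proved in Section \ref{sec:ext}. In Section \ref{sec:nec} we complete the proof of Theorem \ref{thm:char} and prove Theorem \ref{thm:geom}. Section \ref{sec:appl} contains applications.

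\section{Preliminaries}\label{sec:prelim}
\subsection{General notation}
A \emph{dyadic number} is an integer power of $2$. Dyadic cubes are closed, $\ell(Q)$ is the side length of $Q$, and $Q^*$ is the open concentric cube of side length $\frac98\ell(Q)$. In Sections \ref{sec:prelim}--\ref{sec:ext}, constants may depend on $n$, $\A$, $\Omega$, $m_0$ and the order of the derivatives involved. They never depend on $u$, $p$, $\eps$ or the cubes. If $I=(Q_0,\dots,Q_k)$ is a tuple, then $I^{(j)}$ arises by deleting $Q_j$.

\subsection{Truncated Whitney coverings}
Let $\mathcal Q$ be the set of dyadic cubes with $\dist(Q,\Omega)\leq4\diam Q$. Two cubes of $\mathcal Q$ are \emph{neighbours} if they intersect and the ratio of their side lengths lies in $[\frac14,4]$. Let $\Wh\subset\mathcal Q$ be a Whitney decomposition of $\R^n\setminus\overline\Omega$, so that $\diam Q\leq\dist(Q,\Omega)$ for $Q\in\Wh$; see \cite[Chapter VI]{Stein}.

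For dyadic $\eps$, let $\Wh_\eps$ consist of the cubes of $\Wh$ of side length at least $\eps$, and of all dyadic cubes of side length $\eps$ not contained in one of these. This is a locally finite tiling of $\R^n$. A cube of the second kind meets $\overline\Omega$ or contains a cube of $\Wh$, and so $\Wh_\eps\subset\mathcal Q$. If $Q,Q'\in\Wh_\eps$ intersect and $\ell(Q')>\ell(Q)$, then $Q'\in\Wh$ and $\diam Q'\leq\dist(Q',\Omega)\leq5\diam Q$. Intersecting cubes are thus neighbours. It follows that non-intersecting cubes have distance at least a quarter of the larger side length in the maximum norm. Hence $Q^*\cap Q'^*\neq\emptyset$ only for neighbours.

Rescaling one bump function and normalising, we get a partition of unity $(\varphi_Q)_{Q\in\Wh_\eps}$ on $\R^n$ with $\varphi_Q\in\hold_c^\infty(Q^*)$ and $|D^\nu\varphi_Q|\leq C\ell(Q)^{-\nu}$. Near a point outside $\overline\Omega$, neither the covering nor the partition depends on $\eps$ once $\eps$ is small.

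\subsection{Potentials on polynomials}\label{sec:pot}
Let $R=\R[\xi_1,\dots,\xi_n]$, $V_{-1}=Z$, $V_0=V$ and $\B_0=\A$. By Hilbert's syzygy theorem \cite[Chapter 19]{Eisenbud}, there is an exact sequence of finitely generated graded free modules
\begin{equation}\label{eq:res}
0\longrightarrow R\otimes V_q\xrightarrow{\ \B_q[\xi]\ }\cdots\xrightarrow{\ \B_1[\xi]\ }R\otimes V_0\xrightarrow{\ \B_0[\xi]\ }R\otimes V_{-1}
\end{equation}
with $q\leq n-1$. We fix a shortest one and call its length $q=q(\A)$. The grading means that $V_k$ has a basis $(e_{k,a})_a$ with integer weights $b_{k,a}$ such that the entry $(a',a)$ of $\B_k[\xi]$ is homogeneous of degree $b_{k,a}-b_{k-1,a'}$. Here $b_{0,a}=0$ and $b_{-1,a}=-l$. We set $V_{q+1}=0$ and $\B_{q+1}=0$.

Let $\Pol_k^s$ be the span of the monomials $x^\alpha e_{k,a}$ with $|\alpha|=s+b_{k,a}$. The differential operator $\B_k=\B_k[\partial]$ maps $\Pol_k^s$ to $\Pol_{k-1}^s$, and $\B_k\B_{k+1}=0$.

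\begin{lemma}\label{lem:alg}
Let $\A$ have constant rank over $\C$. Then $\ker\A[\xi]=\operatorname{im}\B_1[\xi]$ for all $\xi\in\C^n\setminus\{0\}$. Moreover, there are $s_0\in\N$ and linear maps $h\colon\Pol_k^s\to\Pol_{k+1}^s$, for $-1\leq k\leq q$ and $s\geq s_0$, such that
\begin{equation}\label{eq:homotopy}
\B_{k+1}h+h\B_k=\mathrm{id}\quad\text{on }\Pol_k^s\qquad(0\leq k\leq q).
\end{equation}
\end{lemma}

\begin{proof}
Let $r$ be the rank, and let $f\neq0$ be an $r\times r$ minor of $\A[\xi]$, with $f=1$ if $r=0$. Over the localisation $R_f$, the matrix $\A[\xi]$ has an invertible $r\times r$ block and no non-zero larger minor. It is therefore equivalent to $\operatorname{diag}(\mathrm{id}_r,0)$ and has a free cokernel. So \eqref{eq:res}, localised at $f$, is a resolution of a free module and splits. By hypothesis, the minors $f$ have no common zero in $\C^n\setminus\{0\}$. Evaluating the split sequence at a point with $f(\xi)\neq0$ gives the first claim.

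Let $H^k$, $0\leq k\leq q$, be the cohomology at $R\otimes V_k^*$ of the transposed complex, whose maps are $\mathsf p\mapsto\mathsf p\,\B_k[\xi]$. By the splitting, $(H^k)_f=0$. As $H^k$ is finitely generated, it is annihilated by a power of each $f$. By the Nullstellensatz it is then annihilated by a power of each $\xi_i$, and so it has finite dimension over $\R$.

Give $\xi^\alpha e_{k,a}^*$ the degree $|\alpha|-b_{k,a}$. The transposed complex preserves this degree, and so it is exact at the positions $0,\dots,q$ in every sufficiently large degree $s$. The pairing $(\mathsf p,P)\mapsto(\mathsf p(\partial)P)(0)$ identifies its part of degree $s$ with the dual of
\[
0\longrightarrow\Pol_q^s\longrightarrow\cdots\longrightarrow\Pol_0^s\longrightarrow\Pol_{-1}^s.
\]
This sequence is therefore exact for large $s$. The Moore--Penrose inverses of its maps satisfy \eqref{eq:homotopy}.
\end{proof}

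\section{Simplices in homologically uniform domains}\label{sec:simplices}
\subsection{Examples}
A homeomorphism $f$ is \emph{quasisymmetric} if, for some homeomorphism $\eta$ of $[0,\infty)$, the inequality $|x-a|\leq\lambda|x-b|$ implies $|f(x)-f(a)|\leq\eta(\lambda)|f(x)-f(b)|$. Bi-Lipschitz maps, quasiconformal maps of $\R^n$, and inverses and compositions of quasisymmetric maps are quasisymmetric \cite[Chapters 10, 11]{Heinonen}. Let $\mathbb H=\{y_n>0\}$, and let $B$ be the open unit ball.

\begin{lemma}\label{lem:charts}
Let $\Omega$ be a bounded domain. Suppose that each point of $\partial\Omega$ has an open neighbourhood $U$ and a quasisymmetric homeomorphism $f\colon U\to B$ with $f(U\cap\Omega)=B\cap\mathbb H$. Then $\Omega$ is homologically $q$-uniform for every $q$.
\end{lemma}

\begin{proof}
If $\dist(x,\partial\Omega)\geq2Lt$, then $G_L(x,t)$ is a ball. Otherwise a nearest point $x'\in\partial\Omega$ satisfies $G_L(x,t)\subset G_{3L}(x',t)$ and $G_M(x',t)\subset G_{M+2L}(x,t)$ for all $M$. So we may assume $x\in\partial\Omega$. By compactness we may use finitely many charts, and for $t\leq t_L$ all points below lie in one of them.

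Choose $a$ with $|a-x|=t$ and put $s=|f(a)-f(x)|$. Let $y\in G_L(x,t)$, and let $b\in\partial\Omega$ be such that $f(b)$ is the projection of $f(y)$ onto $\partial\mathbb H$. We have $t/L<|y-x|<Lt<L^2|y-b|$, and so
\[
s/\eta(L)\leq|f(y)-f(x)|\leq\eta(L)s,\qquad|f(y)-f(x)|\leq\eta(L^2)\dist(f(y),\partial\mathbb H).
\]
Thus $f$ maps $G_L(x,t)$ into the set $G_M(f(x),s)$ formed with respect to $\mathbb H$, for some $M=M(L,\eta)\geq2$. This set is convex and non-empty. By the same argument, $f^{-1}$ maps it into some $G_{L'}(x,t)$. The inclusion $G_L(x,t)\subset G_{L'}(x,t)$ therefore factors through a contractible set.
\end{proof}

\subsection{Definition of the chains}
From now on, $\Omega$ is homologically $q$-uniform. A \emph{vertex} is a pair $v=(y,\tau)\in\Omega\times(0,\infty)$; the number $\tau$ will determine a radius of averaging. A \emph{$k$-simplex} is an ordered tuple $\sigma=(v_0,\dots,v_k)$, with repetitions allowed. Chains are finite real combinations of simplices, and $\|c\|$ is the sum of the moduli of the coefficients of $c$. The boundary $\partial$ is the usual one, with $\partial v=1$ for a vertex.

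For each $Q\in\mathcal Q$, fix a point $x_Q\in\overline\Omega$ nearest to $Q$. Let $\lambda\geq1$ be dyadic and $t=\ell(Q)$. A chain is \emph{$\lambda$-admissible for $Q$} if each of its simplices satisfies
\[
y_i\in\lambda^{-1}t\,\mathbb Z^n,\qquad\tau_i\text{ is dyadic with }t/\lambda\leq\tau_i\leq\lambda t,\qquad\operatorname{conv}(y_0,\dots,y_k)\subset G_\lambda(x_Q,t).
\]
For neighbours $Q,Q'$ we have $|x_Q-x_{Q'}|\leq25\diam Q$. Hence there is a dyadic $C_n$ such that
\begin{equation}\label{eq:transfer}
\lambda\text{-admissible for }Q'\quad\Longrightarrow\quad C_n\lambda\text{-admissible for }Q.
\end{equation}

\begin{lemma}\label{lem:fill}
For each dyadic $\lambda\geq1$ there are a dyadic $\lambda'\geq\lambda$ and a constant $C_\lambda$ such that the following holds for all $Q\in\mathcal Q$ with $\ell(Q)\leq t_\lambda$. There is a $\lambda'$-admissible vertex for $Q$. Every $\lambda$-admissible $k$-cycle $z$, $0\leq k\leq q$, is the boundary of a $\lambda'$-admissible chain $c$ with $\|c\|\leq C_\lambda\|z\|$.
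\end{lemma}

\begin{proof}
Let $t=\ell(Q)$ and $\pi(y,\tau)=(y,t)$. The prism operator
\[
(v_0,\dots,v_k)\longmapsto\sum_{i=0}^k(-1)^i(v_0,\dots,v_i,\pi v_i,\dots,\pi v_k)
\]
preserves admissibility and maps $z$ to a chain with boundary $\pi z-z$. We regard $\pi z$ as an affine singular cycle in $G_\lambda(x_Q,t)$. By Definition \ref{def:unif} with $L=\lambda$, it bounds in $G_{L'}(x_Q,t)$. It even bounds an affine chain there. To see this, subdivide barycentrically sufficiently often and replace each singular simplex by the affine simplex with the same vertices; the subdivided cycle differs from $\pi z$ by an affine boundary.

Let $\lambda'\geq2\sqrt nL'$ be dyadic, and move each vertex to a nearest point of $(\lambda')^{-1}t\,\mathbb Z^n$. This is a chain map, it fixes $\pi z$, and it moves points by at most $t/(4L')$. So $z$ bounds a $\lambda'$-admissible chain. Rounding a point of $G_{L'}(x_Q,t)$ gives an admissible vertex.

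The number of $\lambda'$-admissible simplices of dimension at most $q+1$ is bounded independently of $Q$. On their span, $\partial$ is given by a matrix of bounded size with bounded integer entries. Only finitely many such matrices exist, and each has a linear right inverse on its range. This yields $C_\lambda$.
\end{proof}

Given $t_0>0$, we call a tuple $I=(Q_0,\dots,Q_k)$ \emph{small} if its entries are pairwise neighbours in $\mathcal Q$ and have side length at most $t_0$.

\begin{proposition}\label{prop:chains}
There are dyadic numbers $t_0,\Lambda$ and, for each small $I=(Q_0,\dots,Q_k)$ with $k\leq q+1$, a $k$-chain $c(I)$ with the following properties. The chain $c(I)$ is $\Lambda$-admissible for every neighbour of $Q_0$, and $\|c(I)\|\leq C$. For $k=0$ it is a single vertex, and for $k\geq1$
\begin{equation}\label{eq:chainmap}
\partial c(I)=\sum_{j=0}^k(-1)^jc(I^{(j)}).
\end{equation}
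If the homology of $\Omega$ vanishes in degrees $0,\dots,q$, then $t_0$ can be taken arbitrarily large.
\end{proposition}

\begin{proof}
We use induction on $k$, starting with the vertices from Lemma \ref{lem:fill}. The right-hand side of \eqref{eq:chainmap} is a cycle of bounded norm. By \eqref{eq:transfer} it is $\lambda$-admissible for $Q_0$, with $\lambda$ independent of $I$. Lemma \ref{lem:fill} provides $c(I)$. We let $t_0$ be smaller than the finitely many thresholds $t_\lambda$ that occur, and use \eqref{eq:transfer} once more to obtain $\Lambda$.

For the last claim it suffices to show that $t_L$ in Definition \ref{def:unif} can be increased to any given $T$, at the cost of increasing $L'$. For $t\geq t_L$, all the sets $G_L(x,t)$ lie in one compact polyhedron in $\Omega$. Its homology has finite dimension, so all its cycles of degree at most $q$ bound in one non-empty compact subset of $\Omega$. For large $L'$, this subset lies in $G_{L'}(x,t)$ whenever $t_L\leq t\leq T$.
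\end{proof}

\subsection{Averaged integration}
Fix $\rho\in\hold_c^\infty(B)$ with $\rho\geq0$ and $\int\rho=1$, and put $\kappa=1/(2\Lambda^2)$. For a simplex $\sigma=((y_i,\tau_i))_{i=0}^j$ and $w\in B$, let $\sigma_w$ be the affine singular simplex with vertices $y_i+\kappa\tau_iw$. If $\sigma$ is $\Lambda$-admissible for $Q$, then $\sigma_w$ lies in
\[
G_Q:=G_{2\Lambda}(x_Q,\ell(Q))\Subset\Omega.
\]
For a smooth $j$-form $\theta$ on $\Omega$ we define
\[
\langle\theta,\sigma\rangle:=\int_B\rho(w)\Big(\int_{\sigma_w}\theta\Big)\dd w,
\]
and we extend this linearly to chains. Passing to faces commutes with $\sigma\mapsto\sigma_w$, so Stokes' theorem gives
\begin{equation}\label{eq:stokes}
\langle\dd\theta,c\rangle=\langle\theta,\partial c\rangle.
\end{equation}
We write $M_Q(f):=\ell(Q)^{-n}\int_{G_Q}|f|\,\dd y$.

\begin{lemma}\label{lem:avg}
Let $\theta=\partial^\beta f(y)P(x-y)\,\dd y^J$, where $f\in\hold^\infty(\Omega)$, $|J|=j$, and $P$ is a homogeneous polynomial of degree $g$. Let $\sigma$ be a $j$-simplex that is $\Lambda$-admissible for $Q$, and let $t=\ell(Q)$. Then $\langle\theta,\sigma\rangle$ is a polynomial in $x$ whose coefficients are integrals of $f$ against kernels in $\hold_c^\infty(\Omega)$. For $x\in Q$, $\nu\geq0$ and $0\leq\mu\leq|\beta|$,
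\[
|D_x^\nu\langle\theta,\sigma\rangle|\leq C\,t^{g+j-|\beta|+\mu-\nu}M_Q(D^\mu f),
\]
with $C$ also depending on $P$ and $\beta$.
\end{lemma}

\begin{proof}
For $a$ in the standard simplex $\Delta^j$, put $y(a)=\sum a_iy_i$ and $\tau(a)=\sum a_i\tau_i\in[t/\Lambda,\Lambda t]$. Then
\[
\langle\theta,\sigma\rangle=\int_{\Delta^j}\int_B(\partial^\beta f)\big(y(a)+\kappa\tau(a)w\big)\,\Phi(x,a,w)\,\dd w\,\dd a.
\]
Here $\Phi$ is the product of $\rho(w)$, of $P(x-y(a)-\kappa\tau(a)w)$, and of a $j\times j$ minor of the edge vectors of $\sigma_w$. Thus $|D_x^\nu D_w^i\Phi|\leq Ct^{g+j-\nu}$ for $x\in Q$. For fixed $a$ we integrate by parts $|\beta|-\mu$ times in $w$ and substitute $y=y(a)+\kappa\tau(a)w$. This produces the factor $(\kappa\tau(a))^{\mu-|\beta|-n}$ and proves the estimate. The case $\mu=0$ exhibits the kernels.
\end{proof}

\section{$\A$-free extensions}\label{sec:ext}
Throughout this section, $\A$ and $\Omega$ are as in Theorem \ref{thm:ext} and $q=q(\A)$. We fix an integer $N\geq\max\{m_0,l,s_0+n\}$.

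\subsection{Polynomial-valued forms}
Let $u\in\hold^\infty(\Omega;V)$. We use differential forms in $y\in\Omega$ whose coefficients are polynomials in $x\in\R^n$. The exterior derivative $\dd$ acts on $y$ and the operators $\B_k$ act on $x$, so they commute. The starting point is the Taylor polynomial
\[
\theta^0:=T^N[u]:=\sum_{|\alpha|\leq N}\partial^\alpha u(y)\frac{(x-y)^\alpha}{\alpha!}.
\]
It satisfies $\A T^N[u]=T^{N-l}[\A u]$, and its differential telescopes:
\begin{equation}\label{eq:dT}
\dd T^N[u]=\sum_{|\alpha|=N}\sum_{i=1}^n\partial_i\partial^\alpha u(y)\frac{(x-y)^\alpha}{\alpha!}\,\dd y_i.
\end{equation}

A form is \emph{of type $(j,k)$} if it is a finite sum, with data independent of $u$, of terms
\begin{equation}\label{eq:type}
\partial^\beta u_i(y)\,P(x-y)\,\dd y^J,\qquad|J|=j,\quad|\beta|\geq N+1,\quad P\in\Pol_k^{|\beta|-j}.
\end{equation}
It is \emph{of $\A$-type $(j,k)$} if it is such a sum of terms
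\begin{equation}\label{eq:Atype}
\partial^\gamma(\A u)_i(y)\,P(x-y)\,\dd y^J,\qquad|J|=j,\quad|\gamma|+l\geq N+1,\quad P\in\Pol_k^{|\gamma|+l-j}.
\end{equation}
Forms of $\A$-type $(j,k)$ are also of type $(j,k)$. By the product rule, $\dd$ raises $j$ by one in both classes. Since $j\leq n$, all the spaces $\Pol_k^s$ that occur have $s\geq N+1-n\geq s_0$. So we may let $h$ act by $P(x-y)\mapsto(hP)(x-y)$. This raises $k$ by one in both classes, and \eqref{eq:homotopy} remains valid.

\begin{lemma}\label{lem:forms}
There are forms $\theta^k$ of type $(k,k)$ for $1\leq k\leq q$, and forms $\psi^k$ of $\A$-type $(k+1,k)$ for $0\leq k\leq q$, such that, with $\theta^{q+1}=0$,
\[
\dd\theta^k=\B_{k+1}\theta^{k+1}+\psi^k\qquad(0\leq k\leq q).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:dT}, $\dd\theta^0$ is of type $(1,0)$. Define $\theta^{k+1}:=h\,\dd\theta^k$ and $\psi^k:=h\,\B_k\dd\theta^k$. The identity is then \eqref{eq:homotopy}, and $\theta^{q+1}=0$ because $V_{q+1}=0$. The form $\psi^0=h\,\dd T^{N-l}[\A u]$ is of $\A$-type $(1,0)$, by \eqref{eq:dT} for $\A u$ and $N-l$. For $k\geq1$,
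\[
\psi^k=h\,\dd(\B_k\theta^k)=h\,\dd(\dd\theta^{k-1}-\psi^{k-1})=-h\,\dd\psi^{k-1},
\]
and the claim follows by induction.
\end{proof}

\subsection{Definition of the approximate extensions}
For a tuple $I=(Q_0,\dots,Q_k)$ with $0\leq k\leq q$, we define the $V_k$-valued polynomial
\[
\omega_I^k:=\begin{cases}\langle\theta^k,c(I)\rangle&\text{if $I$ is small},\\0&\text{otherwise}.\end{cases}
\]
By Lemma \ref{lem:avg}, this makes sense for all $u\in\lebe^1(\Omega;V)$ and depends linearly and continuously on $u$. It does not involve $\eps$.

Let $\eps\leq t_0/64$ be dyadic. A \emph{$k$-cochain} $\eta$ assigns a smooth function $\eta_I$ on $Q_I^*:=Q_0^*\cap\dots\cap Q_k^*$ to each ordered tuple $I$ of $k+1$ cubes of $\Wh_\eps$ with $Q_I^*\neq\emptyset$. A $(-1)$-cochain is a smooth function on $\R^n$. Put
\[
(\delta\eta)_I:=\sum_j(-1)^j\eta_{I^{(j)}},\qquad(K\eta)_I:=\sum_{Q\in\Wh_\eps}\varphi_Q\,\eta_{(Q,I)}.
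\]
The operators $\B_k$ act on each $\eta_I$ and commute with $\delta$. Since $\sum\varphi_Q=1$, we have $\delta K+K\delta=\mathrm{id}$ on $k$-cochains for $k\geq0$. We regard $\omega^k$ as a $k$-cochain, set $\omega^{q+1}=\eta^{q+1}=0$, and define by downward recursion
\begin{equation}\label{eq:defS}
\eta^k:=\omega^k-\B_{k+1}K\eta^{k+1}\quad(0\leq k\leq q),\qquad S_\eps u:=K\eta^0\in\hold^\infty(\R^n;V).
\end{equation}

Let $e^k:=\delta\omega^k-\B_{k+1}\omega^{k+1}$. By \eqref{eq:chainmap}, \eqref{eq:stokes} and Lemma \ref{lem:forms}, for smooth $u$,
\begin{equation}\label{eq:defect}
e_I^k=\langle\psi^k,c(I)\rangle\qquad\text{if $I$ is small}.
\end{equation}
As $\B_{k+1}\B_{k+2}=0$, we have $\B_{k+1}\eta^{k+1}=\B_{k+1}\omega^{k+1}$. Together with $\delta K=\mathrm{id}-K\delta$, this gives
\begin{equation}\label{eq:rec}
\delta\eta^k=e^k+\B_{k+1}K\delta\eta^{k+1}.
\end{equation}
Finally, on $Q^*$ we have $S_\eps u=(\delta K\eta^0)_Q$, that is,
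\begin{equation}\label{eq:local}
S_\eps u=\omega_Q^0-(\B_1K\eta^1)_Q-(K\delta\eta^0)_Q.
\end{equation}

\subsection{Pointwise bounds}
\begin{lemma}\label{lem:point}
Let $Q\in\Wh_\eps$ with $t:=\ell(Q)\leq t_0/4$, and let $0\leq m\leq N$. On $Q$ we have
\begin{align}
|S_\eps u-\omega_Q^0|&\leq Ct^mM_Q(D^mu),\label{eq:p1}\\
|D^mS_\eps u|&\leq CM_Q(D^mu),\label{eq:p2}\\
|\A S_\eps u|&\leq CM_Q(\A u),\label{eq:p3}
\end{align}
for all $u\in\lebe^1(\Omega;V)$ for which the derivative on the right is locally integrable in $\Omega$.
\end{lemma}

\begin{proof}
As $G_Q\Subset\Omega$, we may assume by mollification that $u$ is smooth. Fix $x\in Q$. Every tuple $I$ with $x\in Q_I^*$ consists of neighbours of $Q$. It is therefore small, and $c(I)$ is $\Lambda$-admissible for $Q$. For a cochain $\zeta$ with values in $V_k$, we write $\zeta=O(M)$ if its components satisfy
\[
|D^\nu\zeta_{I,a}(x)|\leq C_\nu\,t^{b_{k,a}-\nu}M\qquad\text{for all $\nu$, all $a$, and all $I$ with }x\in Q_I^*.
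\]
This property is preserved by $K$, by the bounds on $\varphi_{Q'}$. It is preserved by $\B_k$, by the definition of the weights.

In a term \eqref{eq:type}, the component $a$ of $P$ has degree $|\beta|-j+b_{k,a}$. Since $m\leq|\beta|$, Lemma \ref{lem:avg} applies with $\mu=m$. In a term \eqref{eq:Atype} we apply it to $\A u$ with $\mu=0$. In view of \eqref{eq:defect}, we obtain
\[
\omega^k=O(t^mM_Q(D^mu))\ \ (k\geq1),\qquad e^k=O(t^mM_Q(D^mu)),\qquad e^k=O(t^lM_Q(\A u)).
\]
By \eqref{eq:defS}, \eqref{eq:rec} and downward induction, $\eta^1$ obeys the first bound and $\delta\eta^0$ obeys the other two. Now \eqref{eq:local}, $b_{0,a}=0$ and $\A\B_1=0$ yield
\[
|D^\nu(S_\eps u-\omega_Q^0)(x)|\leq Ct^{m-\nu}M_Q(D^mu),\qquad|\A(S_\eps u-\omega_Q^0)(x)|\leq CM_Q(\A u).
\]
It remains to bound $D^m\omega_Q^0=\langle T^{N-m}[D^mu],c(Q)\rangle$ and $\A\omega_Q^0=\langle T^{N-l}[\A u],c(Q)\rangle$. By Lemma \ref{lem:avg} with $j=\mu=0$ and $g=|\beta|$, they are at most $CM_Q(D^mu)$ and $CM_Q(\A u)$, respectively.
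\end{proof}

\subsection{Finishing the proof of Theorem \ref{thm:ext}}
\emph{Step 1: Large cubes.} Put
\[
\Omega':=\R^n\setminus\bigcup\{Q\in\Wh\colon\ell(Q)>t_0/4\}.
\]
This is a bounded open set, and it contains all points at distance at most $t_0/4$ from $\Omega$. On a cube $Q\in\Wh$ with $\ell(Q)>t_0/4$, the field $S_\eps u$ is independent of $\eps$. It is a linear function of the polynomials $\omega_I^k$, where $I$ runs through the tuples of neighbours of $Q$. These all vanish if $\ell(Q)>4t_0$, and only finitely many cubes $Q$ remain. So the $S_\eps u$ are supported in a fixed ball. On $\R^n\setminus\Omega'$, the field $S_\eps u$ and its derivatives depend only on finitely many bounded linear functionals of $u\in\lebe^1(\Omega;V)$, and
\begin{equation}\label{eq:large}
|D^\nu S_\eps u|\leq C\|u\|_{\lebe^1(\Omega)}\qquad\text{on }\R^n\setminus\Omega'.
\end{equation}

\emph{Step 2: Uniform bounds.} Define
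\[
\mathcal M_\eps f:=\sum_{Q\in\Wh_\eps,\ \ell(Q)\leq t_0/4}M_Q(f)\,\mathbf 1_Q.
\]
The sets $G_Q$, $Q\in\Wh_\eps$, have uniformly bounded overlap. Indeed, a point $y$ lies in boundedly many $G_Q$ for each fixed side length. If $y\in G_Q$ and $\ell(Q)>\eps$, then $x_Q\in\partial\Omega$, so $\ell(Q)$ is comparable to $\dist(y,\partial\Omega)$. Hence boundedly many side lengths occur. As $|G_Q|\leq C\ell(Q)^n$, H\"older's inequality gives
\begin{equation}\label{eq:Mp}
\|\mathcal M_\eps f\|_{\lebe^p(\R^n)}\leq C\|f\|_{\lebe^p(\Omega)}\qquad(1\leq p\leq\infty).
\end{equation}
The cases $p=1$ and $p=\infty$ imply, for measurable $E$ and $\lambda>0$,
\[
\int_E\mathcal M_\eps f\,\dd x\leq C\|(|f|-\lambda)_+\|_{\lebe^1(\Omega)}+C\lambda|E|.
\]
So the family $(\mathcal M_\eps f)_\eps$ is equi-integrable for every $f\in\lebe^1(\Omega)$.

\emph{Step 3: Convergence.} By \eqref{eq:p2}, \eqref{eq:large} and \eqref{eq:Mp}, the operators $S_\eps$ are uniformly bounded on $\lebe^1$ and on $\lebe^\infty$. Near a point outside $\overline\Omega$, $S_\eps u$ does not depend on $\eps$ once $\eps$ is small. Let $u\in\hold_c^\infty(\Omega;V)$, extended by zero, and let $x\in\overline\Omega$. A cube $Q\in\Wh_\eps$ containing $x$ has side length $\eps$. By \eqref{eq:p1} and Taylor's theorem,
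\[
|S_\eps u(x)-u(x)|\leq C\eps\|Du\|_{\lebe^\infty}+C\eps^{N+1}\|D^{N+1}u\|_{\lebe^\infty}.
\]
By dominated convergence, $S_\eps u$ converges in $\lebe^1(\R^n;V)$ as $\eps\to0$. By density and the uniform bound, the limit
\[
\E u:=\lim_{\eps\to0}S_\eps u
\]
exists in $\lebe^1(\R^n;V)$ for every $u\in\lebe^1(\Omega;V)$. It is linear in $u$, equals $u$ in $\Omega$, is smooth outside $\overline\Omega$, and is supported in a fixed ball.

\emph{Step 4: Conclusion.} Let $u\in\sobo^{m,p}(\Omega;V)$ and $j\leq m\leq m_0$. By \eqref{eq:p2} and Steps 1 and 2, the fields $D^jS_\eps u$ are equi-integrable and bounded in $\lebe^p(\R^n)$ by $C\|u\|_{\sobo^{m,p}(\Omega)}$. By the Dunford--Pettis theorem they converge weakly in $\lebe^1$, and the limit is $D^j\E u$. Lower semicontinuity of the $\lebe^p$-norm gives (a). The same argument on $\Omega'$, with \eqref{eq:p3} in place of \eqref{eq:p2}, gives (b).

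For (c), let $X$ be the common kernel of the finitely many functionals from Step 1. If $u\in X$ is $\A$-free, then $\A\E u$ vanishes in $\Omega'$ by (b). Outside $\overline\Omega$ it is a smooth function, and it vanishes on $\R^n\setminus\Omega'$. Hence $\A\E u=0$ in $\R^n$. Finally, (d) follows from the last claim of Proposition \ref{prop:chains} and Step 1. \qed

\medskip
Together with Lemma \ref{lem:charts}, this proves (a)$\Rightarrow$(b) in Theorem \ref{thm:char}.

\section{Necessity of the rank condition and cuspidal domains}\label{sec:nec}
We first make the extension property quantitative. Let $\Omega^\eta:=\{x\colon\dist(x,\Omega)<\eta\}$.

\begin{lemma}\label{lem:baire}
If $\Omega$ has the $(\A,m,p)$-extension property, then there are $\eta,C>0$ such that every $\A$-free $u\in\sobo^{m,p}(\Omega;V)$ has an $\A$-free extension $U$ with $\|U\|_{\sobo^{m,p}(\Omega^\eta)}\leq C\|u\|_{\sobo^{m,p}(\Omega)}$.
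\end{lemma}

\begin{proof}
The $\A$-free $\sobo^{m,p}$-fields on an open set form a Banach space. The one on $\Omega$ is covered by the ranges of the restriction maps from $\Omega^{1/j}$, $j\in\N$. By Baire's theorem one of these ranges is not meagre, and the open mapping theorem applies.
\end{proof}

\subsection{On the operator}
Consider the following hexagon and the prism over it, which is a Lipschitz domain:
\[
\Sigma:=\{(x_1,x_2)\colon|x_1|<1,\ |x_1|<x_2<|x_1|+1\},\qquad\Pi:=\Sigma\times(-1,1)^{n-2}.
\]

\begin{theorem}\label{thm:nec}
Suppose that $\A$ does not have constant rank over $\C$. Then there is an orthogonal image of $\Pi$ which fails the $(\A,m,p)$-extension property for all $m\in\N_0$ and all $1\leq p\leq\infty$.
\end{theorem}

The proof is a blow-up argument at the convex edge, the concave edge or a face of $\Pi$. We may use complex-valued fields, by extending real and imaginary parts separately. Two lemmas are needed.

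\begin{lemma}\label{lem:smith}
Let $M(s)$ be a matrix over $\C[s]$ whose rank at $s_*$ is less than its maximal rank. Then there are $w\in\ker M(s_*)$, $b\geq1$ and polynomial rows $\mathsf q,\mathsf p$ such that
\[
\mathsf q(s)M(s)=(s-s_*)^b\,\mathsf p(s),\qquad\mathsf p(s_*)w\neq0.
\]
\end{lemma}

\begin{proof}
Write $M=P_1DP_2$ in Smith normal form, with $P_1,P_2$ invertible over $\C[s]$. Some diagonal entry of $D$ has the form $D_{jj}=(s-s_*)^bg(s)$ with $b\geq1$ and $g(s_*)\neq0$. Take $\mathsf q=e_j^\top P_1^{-1}$, $\mathsf p=g\,e_j^\top P_2$ and $w=P_2(s_*)^{-1}e_j$.
\end{proof}

\begin{lemma}\label{lem:blow}
Write $x=(x',x'')\in\R^j\times\R^{n-j}$. Let $a\in\R^j$, $\vartheta\in\R^{n-j}$, let $O\subset\R^{n-j}$ be open, and let $\chi\in\hold_c^\infty(O)$. For large $t$, let $F_t$ be $\A$-free in $\{|x'-a|<\eta\}\times O$, with $\lebe^p$-norm at most $Ct^{-j/p}$. Then, along a sequence $t\to\infty$, the fields
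\[
v_t(z):=\int_OF_t(a+z/t,x'')\,e^{-\mathrm it\vartheta\cdot x''}\chi(x'')\,\dd x''
\]
converge in distributions to some $v$ on $\R^j$ with $\A[(\partial_z,\mathrm i\vartheta)]v=0$. Here $v\in\lebe^p(\R^j)$ if $p>1$, and $v$ is a finite measure if $p=1$. For $j=n$, the integration is omitted.
\end{lemma}

\begin{proof}
The $v_t$ are bounded in $\lebe^p(\{|z|<t\eta\})$, which gives the limit $v$. Test $t^{-l}\A F_t=0$ with $e^{-\mathrm it\vartheta\cdot x''}\chi(x'')$ in the variable $x''$. The terms with no derivative on $\chi$ add up to $\A[(\partial_z,\mathrm i\vartheta)]v_t$. Each other term is a negative power of $t$ times a $z$-derivative of a field like $v_t$, with $\chi$ replaced by one of its derivatives. These terms tend to zero in distributions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nec}]
Let $r$ be the maximal rank of $\A[\xi]$ on $\C^n$. There is $\zeta\neq0$ at which the rank is less than $r$. In each of the two cases below, we first choose orthonormal coordinates depending only on $\A$. We then assume that $\Pi$ has the $(\A,m,p)$-extension property, and we denote by $U_t$ the extension of a field $u_t$ to $\Pi^\eta$ given by Lemma \ref{lem:baire}. We may assume $\eta<\frac14$, and we always take $\int\chi=1$.

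\emph{Case 1: $\zeta$ can be chosen real.} Normalise $|\zeta|=1$. A non-zero $r\times r$ minor of $\A[\xi]$ is homogeneous, so it does not vanish identically on the real hyperplane $\zeta+\zeta^\perp$. We can thus choose coordinates such that $\zeta=e_2$ and $M(s):=\A[se_1+e_2]$ has maximal rank $r$. Apply Lemma \ref{lem:smith} with $s_*=0$, put $s=\xi_1/\xi_2$, and multiply by a high power of $\xi_2$. We obtain $w\in\ker\A[e_2]$ and homogeneous polynomial rows $\mathsf Q,\mathsf P$ with
\begin{equation}\label{eq:QP}
\mathsf Q(\xi_1,\xi_2)\,\A[(\xi_1,\xi_2,0)]=\xi_1^b\,\mathsf P(\xi_1,\xi_2),\qquad c:=\mathsf P(0,1)w\neq0.
\end{equation}
Let $k=\deg\mathsf P$ and fix $0\neq f\in\hold_c^\infty((1,2))$. We use Lemma \ref{lem:blow} with $j=2$, $\vartheta=0$, $O=(-1,1)^{n-2}$ and $F_t=\partial_2^mU_t$. By \eqref{eq:QP}, the scalar distribution $g:=\mathsf P(\partial)v$ satisfies $\partial_1^bg=0$. Every mollification of $g$ is therefore a polynomial in $z_1$, and it belongs to $\lebe^p(\R^2)$. Hence $g=0$ if $p<\infty$, and $g$ is independent of $z_1$ if $p=\infty$.

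If $p<\infty$, take $u_t(x)=t^{-m}f(tx_2)w$ and $a=(0,0)$. This field is $\A$-free. Its support in $\Pi$ has measure at most $Ct^{-2}$, so $\|u_t\|_{\sobo^{m,p}(\Pi)}\leq Ct^{-2/p}$, as required. On the wedge $\{z_2>|z_1|\}$ we have $v=f^{(m)}(z_2)w$, and so $g=cf^{(m+k)}(z_2)$ there. This contradicts $g=0$.

If $p=\infty$, take $a=(0,1)$ and
\[
u_t(x)=t^{-m}f\big(t(x_2-1)\big)\,\mathbf 1_{\{x_1>0\}}\,w.
\]
The support of $u_t$ in $\Pi$ lies in $\{x_1>1/t\}$. So $u_t$ is smooth and $\A$-free in $\Pi$, and $\|u_t\|_{\sobo^{m,\infty}(\Pi)}\leq C$. Now $v=f^{(m)}(z_2)\mathbf 1_{\{z_1>0\}}w$ on $\{z_2<|z_1|\}$. For $z_2<2$, this gives $g=cf^{(m+k)}(z_2)$ where $z_1>2$, and $g=0$ where $z_1<-2$. This contradicts the independence of $z_1$.

\emph{Case 2: The rank is $r$ on $\R^n\setminus\{0\}$.} By homogeneity, $\operatorname{Re}\zeta\neq0$. After scaling $\zeta$ and choosing coordinates, $\zeta=(s_*,\mathrm i\vartheta)$ with $\operatorname{Re}s_*=1$ and $\vartheta\in\R^{n-1}$. The matrix $M(s):=\A[(s,\mathrm i\vartheta)]$ has rank $r$ at $s=\mathrm i$, so Lemma \ref{lem:smith} applies at $s_*$. The fields
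\[
u_t(x)=t^{-m}e^{t\zeta\cdot(x-e_1)}w
\]
are $\A$-free, and $\|u_t\|_{\sobo^{m,p}(\Pi)}\leq Ct^{-1/p}$ since $x_1<1$ in $\Pi$. Use Lemma \ref{lem:blow} with $j=1$, $a=1$, $O=(\frac54,\frac32)\times(-1,1)^{n-2}$ and $F_t=\partial_1^mU_t$. The limit satisfies $M(\partial)v=0$, and $v(z)=s_*^me^{s_*z}w$ for $z<0$. The tempered distribution $g:=\mathsf p(\partial)v$ solves $(\partial-s_*)^bg=0$ on $\R$. It equals $s_*^m(\mathsf p(s_*)w)e^{s_*z}$ for $z<0$, and hence everywhere. This function grows exponentially, a contradiction.
\end{proof}

This proves (c)$\Rightarrow$(a) and completes the proof of Theorem \ref{thm:char}.

\subsection{On the regularity of $\partial\Omega$}
\begin{proof}[Proof of Theorem \ref{thm:geom}]
On (a). A quasidisc is the image of a disc under a quasiconformal map of $\R^2$, so (i)$\Rightarrow$(ii) follows from Lemma \ref{lem:charts}. Theorem \ref{thm:ext} gives (ii)$\Rightarrow$(iii), and (iii)$\Rightarrow$(iv) is trivial.

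Assume (iv), and let $v$ be a function with $\nabla v\in\lebe^2(\Omega)$. Then $\nabla^\perp v$ has a divergence-free $\lebe^2$-extension to a neighbourhood of $\overline\Omega$. By the Schoenflies theorem we may shrink this neighbourhood to a simply connected one. There the extension is $\nabla^\perp\tilde v$ for some $\tilde v$ with $\tilde v=v$ in $\Omega$. After a cut-off, $v$ has an extension to $\R^2$ with gradient in $\lebe^2$, and the open mapping theorem gives a corresponding bound. A Jordan domain with this property is a quasidisc, by the theorem of \textsc{Vodop'yanov, Gol'dshtein \& Latfullin} \cite{VGL}; see also \cite{Jones}.

On (b). The set $\Omega$ in question is the inward cusp of \cite[Section 8.2]{GS}, where its $(\eps,\delta)$-property is recorded. Let $f\in\hold_c^\infty((1,2))$ with $\int f=1$. For small $t>0$, the field
\[
u_t(x):=f(x_n/t)\Big(\frac{x'}{|x'|^{n-1}},0\Big)
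\]
is divergence-free in $\Omega$. On its support in $\Omega$ we have $t<x_n<2t$, $|x'|>t^3$ and $|u_t|+|Du_t|\leq Ct^{-1}|x'|^{1-n}$. With $\gamma:=\frac1p+3(n-1)(\frac1p-1)$, this gives
\begin{equation}\label{eq:upper}
\|u_t\|_{\sobo^{1,p}(\Omega)}\leq Ct^{\gamma-1}|\log t|.
\end{equation}

Suppose that Lemma \ref{lem:baire} provides extensions $U_t$. Let $B'=\{|x'|<(4t)^3\}$, and consider the cylinder $B'\times(-t,s)$ for $2t<s<3t$. Its bottom and its lateral boundary lie in $\Omega$, and the flux of $u_t$ through them is $c_nt$ with $c_n>0$. By Gauss' theorem, $\int_{B'}|U_t(x',s)|\,\dd x'\geq c_nt$ for almost every $s$. Moreover, $U_t(x',s)=0$ for $(3t)^3<|x'|<(4t)^3$. Poincar\'e's inequality on $B'$ thus gives $\int_{B'}|DU_t(x',s)|\,\dd x'\geq ct^{-2}$. Integrating in $s$ and using H\"older's inequality, we find
\[
\|DU_t\|_{\lebe^p(B'\times(2t,3t))}\geq ct^{-1}\big(t^{3(n-1)+1}\big)^{\frac1p-1}=ct^{\gamma-2}.
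\]
As $t\to0$, this contradicts \eqref{eq:upper} and Lemma \ref{lem:baire}.
\end{proof}

\section{Applications}\label{sec:appl}
We close with three consequences of Theorem \ref{thm:ext}. Let $\A$ and $\Omega$ be as in that theorem. Let $\mathcal S$ be the space of restrictions to $\Omega$ of smooth $\A$-free fields defined near $\overline\Omega$.

\begin{corollary}\label{cor:appl}
Let $1\leq p<\infty$.
\begin{enumerate}
\item For every $m\in\N_0$, the space $\mathcal S$ is dense in the space of $\A$-free fields in $\sobo^{m,p}(\Omega;V)$.
\item There are a finite dimensional space $Y\subset\mathcal S$ and a bounded linear map $P\colon\lebe^p(\Omega;V)\to Y$ such that, for every $\A$-free $u\in\lebe^p(\Omega;V)$, the field $\E(u-Pu)$ is $\A$-free in $\R^n$ and has mean zero.
\item If $p>1$, every $\A$-free $u\in\lebe^p(\Omega;V)$ can be written as $u=\B_1v+Pu$, where $v$ depends linearly on $u$ and $\sum_a\|v_a\|_{\sobo^{b_{1,a},p}(\Omega)}\leq C\|u\|_{\lebe^p(\Omega)}$.
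\end{enumerate}
\end{corollary}

\begin{proof}
For (a), take $m_0\geq m$ and mollify $\E u$. For (b), the conditions $u\in X$ and $\int\E u\,\dd x=0$ define a closed subspace of finite codimension in the space of $\A$-free $\lebe^p$-fields. By (a), it has a complement $Y\subset\mathcal S$. Extend the projection onto $Y$ to $\lebe^p(\Omega;V)$ by the Hahn--Banach theorem.

For (c), regard $F=\E(u-Pu)$ as an $\A$-free field of mean zero on a large torus. By Lemma \ref{lem:alg}, $\B_1[\mathrm i\xi]$ has range $\ker\A[\mathrm i\xi]$ for $|\xi|=1$. Its rank is therefore constant, and its Moore--Penrose inverse $\B_1[\mathrm i\xi]^\dagger$ is smooth on the sphere. Put $\widehat v(0)=0$ and
\[
\widehat v_a(\xi):=|\xi|^{-b_{1,a}}\big(\B_1[\mathrm i\xi/|\xi|]^\dagger\widehat F(\xi)\big)_a\qquad(\xi\neq0).
\]
Then $\B_1v=F$, and the estimate follows from the periodic Mikhlin multiplier theorem.
\end{proof}

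For $\A=\diver^k$ and $p=1$, part (b) supplies the extension modulo a finite dimensional space that \textsc{Schiffer} \cite{Schiffer23} assumes of the domain in his Sobolev-type inequalities. Part (c) is a Poincar\'e lemma for all operators of constant rank over $\C$. A lemma of this kind was proved for $n=2$ in \cite{GSrank}; for the de Rham and BGG complexes on Lipschitz domains, see \cite{CM} and \cite{CH}.

\end{document}
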